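# Every contact 3-manifold has support genus at most one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed contact 3-manifold is supported by an open book of genus one. The open book can be chosen to contain any given Legendrian link on a page. This answers Problem 3.45 of the K3 list and a question of Onaran. The analogous statement for Lefschetz fibrations on Stein surfaces is false.

## 1. Introduction

Contact 3-manifolds are closed, connected, positive and cooriented. The *support genus* sg(ξ) is the least genus of a page of an open book supporting ξ [EO].

Etnyre [E1] proved that overtwisted structures have sg = 0 and that some fillable ones have sg > 0. He remarked that genus one might always suffice. Whether sg can exceed one, or be arbitrarily large, is Problem 3.45(a),(b) of [K3].

The bound sg ≤ 1 was known for special families. These include tight structures on various torus bundles (Van Horn-Morris [V]) and unit cotangent bundles (Massot [Ma]). The most recent results are the following.

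- Orbegozo Rodriguez and Stenhede [OS] proved that the support genus of a connected sum is at most the maximum over the summands.
- Stenhede [St] proved sg ≤ 1 for structures of maximal twisting −1 on Seifert manifolds with oriented base of positive genus and at most one exceptional fibre. This covers the Boothby–Wang bundles, which had been candidates for large support genus. That paper records the general problem as open.

We settle the general problem.

**Theorem A.** *Every contact 3-manifold is supported by an open book of genus one.*

Onaran [O2, Question 3.5] asked whether a Legendrian knot can have support genus two. It cannot.

**Theorem B.** *Every Legendrian link in every contact 3-manifold lies on a page of a supporting open book of genus one, with page framing equal to contact framing.*

Every Stein surface carries a positive allowable Lefschetz fibration over the disc (a PALF), by Loi–Piergallini and Akbulut–Ozbagci. Here genus one does not suffice.

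**Theorem C.** *Let ξ be the Boothby–Wang structure on the circle bundle of Euler number −n < 0 over a surface of genus g ≥ 1. Suppose W carries a PALF of genus at most one whose boundary open book supports ξ. Then*

$$2\chi(W)+3\sigma(W)\le n-2g-1 .$$

*In particular, for d ≥ 4 the Milnor fibre of $z_1^d+z_2^d+z_3^d$ has no PALF of genus at most one compatible with its Stein structure.*

**Method.** Li and Mak [LM] study an arbitrary contact manifold by joining it to a rigid model. Their Donaldson caps show that it is Stein cobordant to a circle bundle [LM, §3.3].

We follow this strategy, but need control of the attaching curves, so we prove our own version of the reduction (Proposition 2). Every monodromy is a shear of one fixed flat surface, composed with left-handed twists about curves of degree one for a circle-valued function x. In other words, every contact manifold is Stein cobordant to a graph manifold along sections of x. The function x then defines a genus one open book on a manifold that differs from the given one by two contact surgeries.

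The pages are necklaces of pairs of pants, as in [V]. Finishing by surgery on Legendrian knots in pages is also the last step of [St]. Theorem C adapts the bound on exceptional spheres by a maximal surface in [LM, §3.2].

## 2. Standard facts

A contact form α is *compatible* with an open book if α is positive on the binding and dα is positive on the pages. A Legendrian link *lies on a page* if it is in the interior of a page of an open book compatible with some contact form for ξ. Its page and contact framings then agree, because the Reeb field is transverse to both the page and ξ.

**(F1)** *Every Legendrian link lies on a page of an open book with connected binding and genus at least 3* [Gi, E2]. One includes the link in the 1-skeleton of a contact cell decomposition and stabilizes.

Each component is nonseparating in this page, by Stokes' theorem. We may also place the components on distinct pages. To do so, adjust the nearby pages to be Reeb translates near the link, and push the components along the Reeb flow for distinct small times.

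**(F2)** *Contact (±1)-surgery on a sublink of a link lying on a page composes the monodromy with Dehn twists. The page is unchanged, and the other components still lie on it* [E2, Theorem 5.7].

A *contact surgery* on a Legendrian knot replaces a standard neighbourhood by any tight solid torus.

**(F3)** *Suppose a Legendrian link Λ and nonseparating Legendrian knots L₀, L₁ lie on three distinct pages of an open book. Any contact surgery on L₀ ∪ L₁ is supported by an open book of the same genus with Λ on a page.*

This combines known results. The coefficient 0 is excluded by tightness, and the coefficient ∞ changes nothing. Every other contact surgery is a sequence of (±1)-surgeries on iterated push-offs and stabilizations of the knot [DG, DGS]. These knots can be placed on pages close to that of Lᵢ, after stabilizing the open book along boundary-parallel arcs. This changes neither the genus nor Λ; see [E1, Lemma 3.3], [Oz], [O1] and [St, §3.3]. Then (F2) applies.

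**(F4)** *Every contact 3-manifold is obtained from the standard S³ by contact (±1)-surgery on a Legendrian link* [DG].

We also use a remark on Gray's theorem. If every form in a path of contact forms αₛ vanishes on TΛ, then the Gray isotopy preserves Λ. Indeed, its generator X ∈ ker αₛ satisfies $d\alpha_s(X,T\Lambda)=-\dot\alpha_s(T\Lambda)=0$, so X is tangent to Λ.

## 3. A normal form for mapping classes

### The surface

Fix g ≥ 3 and put m = 2g − 3. Take the cylinders

$$C_+=[0,\tfrac12]\times\mathbb R/\mathbb Z,\qquad C_-=[\tfrac12,1]\times\mathbb R/\mathbb Z,$$

with coordinates (x, y) and orientation dx∧dy. We glue them along two *seams*: x = 0 ≡ 1, where we put n = m, and x = ½, where we put n = 4.

At a seam, divide both boundary circles into the intervals

$$I_l=\Big[\frac{l-1/2}{n},\frac{l+1/2}{n}\Big],\qquad l\in\mathbb Z/n .$$

Glue $I_l$ on the left side of the seam to $I_{-l}$ on the right side by y ↦ y − 2l/n. Call the resulting closed surface Σ.

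The left endpoints at heights (l + ½)/n and (l + 2 + ½)/n become identified. So the first seam contains one cone point p, of angle 2πm. The second contains two cone points q₁, q₂, each of angle 4π. Since (m − 1) + 1 + 1 = 2g − 2, the genus of Σ is g. Put Z = {p, q₁, q₂}.

Near a point of Z, let w be the complex function that vanishes there and satisfies dw = dx + i dy. A root of w is a local coordinate, which defines the smooth structure. The map x: Σ → ℝ/ℤ and the closed form dy are smooth.

A *shear* is a map given on each cylinder by (x, y) ↦ (x, y + s(x)), where s is smooth and constant near the ends. We require that at each seam, for some e ∈ ℤ/n,

$$s\equiv e/n \text{ on the left},\qquad s\equiv -e/n\text{ on the right}\pmod 1 .$$

These maps respect the gluing. They form a group S of diffeomorphisms that fix p, preserve x, and preserve w near Z. The two values of e give a surjective homomorphism

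$$\operatorname{rot}:S\to\mathbb Z/m\times\mathbb Z/4 .$$

Let γ = {y = 0} and δ = {x = ¼}. These simple closed curves meet once. The Dehn twist $t_\delta$ is represented by a shear with rot = 0.

Fix a thin annulus A = {|y| ≤ c} about γ, disjoint from Z. Choose a smooth nondecreasing function k: [−c, c] → [0, 1] that is 0 near −c and 1 near c, with k(0) = ½ and k′(0) > 0. Define

$$D(x,y)=(x-k(y),\,y)\ \text{ on }A,\qquad D=\mathrm{id}\ \text{ elsewhere}.$$

This is a left-handed Dehn twist about γ.

**Lemma 1.** *The curves h(γ), for h ∈ S, span H₁(Σ∖Z; ℝ).*

*Proof.* The surface Σ∖Z consists of two open cylinders joined along m + 4 open intervals. Modulo the two core circles, its first homology is the cycle space of the dual graph. That space is spanned by cycles using one interval from each seam. Each such cycle is realized by some h(γ), because rot is onto. Each core circle equals ±(h(γ) − γ), where h is a full twist of one cylinder. ∎

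Let G be the mapping class group of (Σ, p). The points q₁, q₂ are not marked.

**Proposition 2.** *For every φ ∈ G and every e ∈ ℤ/m × ℤ/4, there are N ≥ 1 and h₁, …, h_N ∈ S with*

$$\varphi=[\,h_ND\cdots h_2D\,h_1D\,],\qquad \sum_j\operatorname{rot}(h_j)=e .$$

*Proof.* The involution (x, y) ↦ (1 − x, −y) respects the gluing and exchanges the cylinders. Its quotient Q is obtained from C₊ by folding every boundary interval $I_l$ at its midpoint.

Thus Q is a sphere. The two boundary circles of C₊ become disjoint stars T₀ and T₁, with m and 4 leaves. The double cover Σ → Q is branched at the 2g + 1 leaves and at the centre p̄ of T₀.

Cutting along the stars recovers the annulus C₊. Hence an orientation-preserving homeomorphism of Q that preserves each star is isotopic, relative to the branch points, to one induced by a shear of C₊. That shear lifts to an element of S by setting s(1 − x) = −s(x).

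Call an embedded arc *crossing* if it joins a leaf of T₀ to a leaf of T₁ and otherwise avoids the stars. Every crossing arc is isotopic to a shear of the arc y = 0. Its half twist therefore lifts to $hD^{\pm1}h^{-1}$ for some h ∈ S.

*Step 1: $t_\delta$ and the elements $hDh^{-1}$ generate G.* In C₊ consider the crossing arcs

$$y=lx/2\quad(0\le l\le3),\qquad y=-(1-2x)\,l/m\quad(1\le l\le m-1).$$

They form an embedded tree in the plane Q∖{p̄}, whose vertices are all 2g + 1 leaves. The half twists about the edges of such a tree generate the braid group [Se]. So the subgroup in question contains the Dehn twist about the lift of every arc in Q∖{p̄} that joins two leaves and avoids the others.

The image of δ encloses exactly four leaves. Choose a chain of 2g arcs through all the leaves, with the first three inside this circle, the fourth crossing it once, and the rest outside. Their lifts, together with δ, are the Humphries curves. The twists about these curves generate G [FM, §4.4].

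*Step 2: h₀D has finite order in G for some h₀ ∈ S.* Take a round sphere with 2g + 1 equally spaced points on the equator, labelled by ℤ/(2g + 1). For a set J of four labels, let T(J) be the following pair of stars. Join the points of J to the south pole, and the remaining points to the north pole, along meridians.

Choose j with 4j ≡ 1 mod 2g + 1, and put

$$J=\{0,j,2j,3j\},\qquad\text{so that}\qquad J+j=\{1,j,2j,3j\}.$$

Identify Q with the round sphere so that its stars become T(J). The equatorial arc from 0 to 1 is then crossing.

Let ϖ be the half twist about this arc that moves 0 through the southern hemisphere and 1 through the northern. Each of the two affected spokes stays in its own hemisphere and can be straightened to a meridian. So, up to isotopy relative to the branch points, ϖ carries T(J) to T(J + j).

The rotation R by j steps does the same. Hence ϖ⁻¹R is isotopic to a shear. A lift of R has finite order, so some element $hD^{\pm1}h^{-1}h'$ with h, h′ ∈ S has finite order in G. Inverting if necessary and conjugating gives the claim.

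*Step 3.* Let 𝒲 be the subsemigroup of G × ℤ/m × ℤ/4 generated by the elements (hD, rot h). The element u = (h₀D, rot h₀) has finite order, so u⁻¹ ∈ 𝒲. Therefore 𝒲 contains

$$(h,\operatorname{rot}h)=(hh_0D,\operatorname{rot}(hh_0))\,u^{-1}\qquad\text{and}\qquad (D^{-1},0)=u^{-1}(h_0,\operatorname{rot}h_0).$$

It follows that 𝒲 is a group. It contains $(hDh^{-1},0)$ and $(t_\delta,0)$, so it contains G × {0} by Step 1. Since rot is onto, 𝒲 is the whole group. ∎

## 4. A contact form on the mapping torus

Until the last paragraph of Section 6, let (Y, ξ) be **tight**, and let Λ = Λ₁ ∪ … ∪ Λ_ℓ be a nonempty Legendrian link.

By (F1), choose an open book θ: Y∖B → ℝ/2πℤ of genus g ≥ 3 with connected binding, and a compatible form $\alpha_G$ for ξ. Arrange that the Λᵢ are nonseparating curves on distinct pages. Identify the open page containing Λᵢ with Σ∖{p}, preserving orientation, so that Λᵢ = δ.

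Passing from each of these pages to the next defines an element of G. Write each such element as a word as in Proposition 2, and concatenate to get $h_ND\cdots h_1D$. By the proposition, we may prescribe an initial segment, a final segment and the total rot of each word. We can therefore arrange the following.

1. The last shear in each of the ℓ words is the identity.
2. $\sum_j\operatorname{rot}(h_j)=(1,1)$.
3. The curves $\gamma_j=(h_{j-1}\cdots h_1)^{-1}\gamma$ span H₁(Σ∖Z; ℝ). This uses Lemma 1.

Let M be the cyclic union of N blocks Σ × [0, 1], where (z, 1) in block j is glued to (hⱼD(z), 0) in block j + 1. The point p sweeps out a knot K₀. By (2), the points q₁, q₂ together sweep out one knot K₁. Put K = K₀ ∪ K₁ and M° = M∖K.

Between consecutive marked pages, the bundles M∖K₀ and Y∖B have isotopic transition maps. We may therefore identify them, preserving fibres and orientations, so that:

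- on each block, θ is an increasing affine function of the coordinate t ∈ [0, 1];
- small punctured tubes about K₀ are punctured tubular neighbourhoods of B;
- Λᵢ is δ × {0} in block jᵢ + 1, where $h_{j_i}=\mathrm{id}$.

### Three objects on M

Choose smooth functions a, b: [0, 1] → [0, 1] as follows. The function b is 0 for t ≤ ¼, is 1 for t ≥ ½, and has b′ > 0 in between. The function a is 0 for t ≤ ½ and 1 for t ≥ ¾.

Outside A, extend dk by 0 and $e^{-2\pi ik}$ by 1. Write $h_j^*dy=dy+s_j'(x)\,dx$. On block j define

$$\beta=dx-b(t)\,dk,$$

$$F=e^{2\pi ix}\big(1-b(t)+b(t)e^{-2\pi ik}\big),$$

$$\Omega=\big(dy+a(t)\,D^*(s_j'\,dx)\big)\wedge d\theta .$$

Near t = 0 these are dx, $e^{2\pi ix}$ and dy∧dθ. Near t = 1 they are the pullbacks of the same objects by hⱼD. So they are smooth on M. The form Ω is closed, and dθ∧Ω = 0.

In block j, the function F vanishes exactly on the circle Γⱼ = {y = 0, b = ½}. Put Γ = ⋃Γⱼ and

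$$f=\tfrac1{2\pi}\arg F:\ M\setminus\Gamma\to\mathbb R/\mathbb Z .$$

We have

$$\beta\wedge\Omega>0\ \text{ on }M^\circ,\qquad df\wedge\Omega>0\ \text{ on }M^\circ\setminus\Gamma. \tag{4.1}$$

For t ≤ ½, this holds because Ω = dy∧dθ and β(∂ₓ) = df(∂ₓ) = 1. For t ≥ ½, we have $\beta=df=D^*dx$, and both products equal $D^*(dx\wedge dy)\wedge d\theta$.

Let τⱼ be dk∧db on block j and zero elsewhere. This closed form has compact support in M° and is Poincaré dual to Γⱼ. It is supported in t ≤ ½, so it is a **nonnegative function times Ω**. Moreover $d\beta=\sum_j\tau_j$.

Near K the function w is well defined. Write $w=\rho e^{i\sigma}$ and v = Im w. There β = dx, f = x and Ω = dv∧dθ.

**Lemma 3.** *There are a 1-form λ on M° and constants cⱼ such that*

$$d\lambda=\Omega-\sum_j c_j\tau_j,\qquad \lambda=v\,d\theta\ \text{ near }K,\qquad \lambda|_{T\Lambda}=0 .$$

*Proof.* Let λ₀ be v dθ multiplied by a cutoff function equal to 1 near K. The form Ω − dλ₀ is closed, has compact support in M°, and has zero wedge product with dθ. Under the duality $H^2_c(M^\circ;\mathbb R)\cong H_1(M^\circ;\mathbb R)$, its class therefore lies in the kernel of dθ. By the Wang sequence, this kernel is the image of H₁(Σ∖Z; ℝ).

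Transported to the first fibre, Γⱼ becomes $(h_{j-1}D\cdots h_1D)^{-1}\gamma$. This curve is obtained from γⱼ by Dehn twists about $\gamma_1,\dots,\gamma_{j-1}$. So its class is γⱼ plus a combination of those curves. By (3), the Γⱼ span the kernel of dθ. Hence

$$\Omega-d\lambda_0=\sum_j c_j\tau_j+d\mu$$

with μ compactly supported in M°. The form λ = λ₀ + μ has the first two properties.

For the third, let νᵢ be b dk on block jᵢ, be (1 − b) dk on block jᵢ + 1, and be zero elsewhere. It is smooth because $h_{j_i}=\mathrm{id}$ and $D^*dk=dk$. It satisfies $d\nu_i=\tau_{j_i+1}-\tau_{j_i}$, has period ±1 on Λᵢ, and vanishes near K and near the other components of Λ.

Adding multiples of the νᵢ to λ changes the constants cⱼ and makes all periods of λ on Λ zero. Subtracting the differential of a function supported near Λ then gives $\lambda|_{T\Lambda}=0$. ∎

For small ε > 0, put

$$\alpha=\beta+\varepsilon\lambda .$$

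Then $d\alpha=\varepsilon\Omega+\sum_j(1-\varepsilon c_j)\tau_j$ is a positive function times Ω. Near K,

$$\alpha=dx+\varepsilon v\,d\theta, \tag{4.2}$$

which is a positive contact form off K. On the remaining compact set, α∧Ω > 0 for small ε by (4.1). Thus on M°

$$\alpha\wedge d\alpha>0,\qquad d\theta\wedge d\alpha=0,\qquad df\wedge d\alpha>0\ \text{ off }\Gamma,\qquad \alpha|_{T\Lambda}=0. \tag{4.3}$$

Fix ρ₀ < ¼, independent of ε, with the following properties. The tubes Uᵢ = {ρ ≤ ρ₀} about Kᵢ are disjoint solid tori that miss Λ and Γ. On them f = x and (4.2) holds. Let

$$E=M\setminus\{\rho<\rho_0/2\}.$$

We now fill (E, ker α) in two ways.

## 5. The first filling: a genus one open book

On Uᵢ∖Kᵢ, the flow of $\partial_\theta$ preserves w. Put n₀ = m and n₁ = 4.

In a fibre Σ, the set {w = −ρ} near seam i consists of nᵢ points. They lie on the left of the seam at heights (l + ½)/nᵢ. By (2), the return map sends l to l + 1. The return map is a deck transformation of w, so it acts transitively on every other nonzero level of w as well.

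Consequently each fibre of

$$w:U_i\setminus K_i\to\{0<|w|\le\rho_0\}$$

is a **single** orbit, of period 2πnᵢ. This map is thus a principal circle bundle with flat connection dθ. It has a trivialization, with fibre coordinate ζ ∈ ℝ/2πnᵢℤ, in which

$$d\theta=d\zeta+\kappa_i\,d\sigma$$

for a constant κᵢ.

Use this trivialization to add a circle Lᵢ over w = 0. This produces a solid torus Vᵢ = {|w| ≤ ρ₀} × ℝ/2πnᵢℤ and a closed manifold

$$Y'=M^\circ\cup L_0\cup L_1 .$$

The function f = x extends over Vᵢ as i/2 + Re w.

Choose a function κ(ρ) that is 0 near ρ = 0 and equals κᵢ for ρ ≥ ρ₀/4. Define α′ = α outside V₀ ∪ V₁, and

$$\alpha'=dx+\varepsilon v\,\big(d\zeta+\kappa(\rho)\,d\sigma\big)\quad\text{on }V_i .$$

Then α′ = α near E. On Vᵢ we compute

$$\alpha'\wedge d\alpha'=\varepsilon\Big(1+\frac{\varepsilon v^2\kappa'}{\rho}\Big)\,dx\wedge dv\wedge d\zeta,\qquad df\wedge d\alpha'=\varepsilon\,dx\wedge dv\wedge d\zeta .$$

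Fix ε small enough that α′ is a contact form.

**Proposition 4.** *(Γ, f) is a genus one open book on Y′, compatible with α′. The link Λ lies on the page f = ¼. The knots L₀ and L₁ are nonseparating Legendrian curves on the pages f = 0 and f = ½.*

*Proof.* We have df∧dα′ > 0 on Y′∖Γ. So f is a submersion, and dα′ is positive on its fibres.

Along Γⱼ,

$$dF=e^{2\pi ix}\,(-2b'\,dt+\pi i\,k'\,dy),$$

and hence

$$dx\wedge d(\operatorname{Re}F)\wedge d(\operatorname{Im}F)=2\pi b'k'\,dx\wedge dy\wedge dt>0 .$$

Thus (x, F) are positively oriented tubular coordinates about Γⱼ, and f is the angular coordinate. By Ehresmann's theorem, (Γ, f) is an open book, with binding oriented by ∂ₓ. Along Γ we have Ω = dy∧dθ, so α∧Ω > 0 gives α′(∂ₓ) > 0. This proves compatibility.

The page f = ¼ misses V₀ ∪ V₁. In one block it contains exactly one point for each (y, t) ∈ ℝ/ℤ × [0, 1], except for the single pair with y = 0 and b = ½. For |y| ≤ c, this point is the unique solution x ∈ ℝ/ℤ of f = ¼ in A. For other y, it is the point with x = ¼.

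So each block contributes a once-punctured annulus. These annuli are glued cyclically along copies of δ. The page is orientable, so it is a torus with N punctures. It contains Λ, which is Legendrian by (4.3).

The formula for α′ shows that Lᵢ is Legendrian, and it lies in the page f = i/2. On that page dθ = dζ on both sides of Lᵢ. Hence dθ extends to a closed 1-form on the whole page. This form has period 0 on each boundary component and period 2πnᵢ on Lᵢ. So Lᵢ does not separate. ∎

For small ρ₁ we have α′ = dx + εv dζ on {ρ ≤ ρ₁}. These tubes are standard neighbourhoods of L₀ and L₁. Let E′ = Y′∖{ρ < ρ₁} be their exterior.

**Lemma 5.** *There is a contact isotopy of Y′, supported in (V₀ ∪ V₁)∖(L₀ ∪ L₁), that carries E′ into E.*

*Proof.* Fix $\rho_*\in[\rho_1,\rho_0/2]$. Along the torus $\{\rho=\rho_*\}$, the form α′ agrees with the contact form

$$dx+\varepsilon v\,\big(d\zeta+\kappa(\rho_*)\,d\sigma\big).$$

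For this form, $\rho\partial_\rho$ is a contact vector field transverse to the torus. The characteristic foliation of a surface determines the germ of the contact structure. So ker α′ also has a contact vector field transverse to this torus, which we take to point towards increasing ρ.

Cut off its Hamiltonian near the torus. For some η > 0, the resulting flow carries $\{\rho\ge\rho_*-\eta\}$ into $\{\rho\ge\rho_*+\eta\}$. Finitely many of the intervals $(\rho_*-\eta,\rho_*+\eta)$ cover [ρ₁, ρ₀/2]. Compose the corresponding isotopies, working outwards. ∎

## 6. The second filling: the given contact manifold

The complement of the interior of E in Y consists of two solid tori, with cores B and K₁.

**Proposition 6.** *The inclusion E ⊂ Y is isotopic to a contact embedding (E, ker α) → (Y, ξ) that carries Λ to Λ.*

*Proof.* We first extend α from E to a 1-form α₀ on Y with α₀∧dα₀ ≥ 0.

Choose a smooth function u(ρ) with u = 0 for ρ ≤ ρ₀/16, u′ > 0 for ρ > ρ₀/16, and u = ρ for ρ ≥ ρ₀/8. Choose a cutoff χ(ρ) that is 1 for ρ ≤ ρ₀/8 and 0 for ρ ≥ ρ₀/4. For ε′ > 0, put α₀ = α outside U₀ ∪ U₁, and

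$$\alpha_0=d(u\cos\sigma)+(\varepsilon u\sin\sigma+\varepsilon'\chi)\,d\theta\quad\text{on }U_0\cup U_1 .$$

This agrees with (4.2) for ρ ≥ ρ₀/4, and dθ∧dα₀ = 0 everywhere. Moreover

$$\alpha_0\wedge d\alpha_0=\begin{cases}\varepsilon\,uu'\,d\rho\wedge d\sigma\wedge d\theta,&\rho\le\rho_0/8,\\[2pt] dx\wedge(\varepsilon\,dv+\varepsilon'd\chi)\wedge d\theta,&\rho_0/8\le\rho\le\rho_0 .\end{cases}$$

Fix ε′ so small that the second expression is positive. Then α₀ is contact outside {ρ ≤ ρ₀/16}, and it equals ε′dθ on that set. In particular it is smooth along K₁.

To extend over B, use polar coordinates (r, θ) normal to B. Take a tube about B so thin that α₀ = ε′dθ on it away from B, and $\alpha_G\wedge r\,dr\wedge d\theta>0$ on it. In this tube replace ε′dθ by ε′e(r) dθ. Here e is nondecreasing, equals r² near 0, and equals 1 near the boundary of the tube. Extend e by 1 outside the tube.

Now α₀ is smooth on Y, and α₀∧dα₀ ≥ 0. The zero set 𝒵 of α₀∧dα₀ is a union of two compact solid tori. On 𝒵, including along B,

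$$\alpha_0\wedge d\alpha_G+\alpha_G\wedge d\alpha_0=\varepsilon'\big(e\,d\theta\wedge d\alpha_G+e'\,\alpha_G\wedge dr\wedge d\theta\big)>0 .$$

Put $\alpha_s=\alpha_0+s\alpha_G$, and expand αₛ∧dαₛ in powers of s. The constant term is nonnegative and vanishes only on 𝒵. The linear term is positive near 𝒵, and the quadratic term is positive everywhere. By compactness, αₛ is contact for all small s > 0.

On the pages of θ we have $d\alpha_s=s\,d\alpha_G>0$. On B we have $\alpha_s=s\alpha_G>0$. So αₛ is compatible with the original open book (B, θ). It also vanishes on TΛ.

Giroux's uniqueness argument [Gi, E2] joins αₛ to $\alpha_G$ through contact forms. One adds a large multiple of a form e(r) dθ to both and interpolates linearly. All these forms vanish on TΛ, because θ is constant on each Λᵢ. So an isotopy preserving Λ carries ker αₛ to ξ.

Finally, on a compact neighbourhood of E the forms αₛ are contact for all small s ≥ 0, including s = 0. There α₀ = α. Their Gray vector field can be integrated on E for a short time. For small s > 0, this gives a contact embedding (E, ker α) → (Y, ker αₛ) that is isotopic to the inclusion and preserves Λ. Compose it with the isotopy of the previous paragraph. ∎

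**Proof of Theorems A and B.** First let ξ be tight. Lemma 5 and Proposition 6 give a contact embedding of E′ into (Y, ξ) that carries Λ to Λ. Its complement consists of two solid tori, and these are tight because ξ is.

Thus (Y, ξ, Λ) is obtained from (Y′, ker α′, Λ) by contact surgery on L₀ ∪ L₁. By Proposition 4 and (F3), ξ is supported by a genus one open book with Λ on a page.

Now let (Y, ξ) be arbitrary. By (F4), it is obtained by contact (±1)-surgery on a link Λ′ in the standard S³. The glued-in solid tori are standard neighbourhoods of Legendrian knots, so a Legendrian isotopy moves Λ off them. Apply the tight case to Λ ∪ Λ′ ⊂ S³, and then apply (F2) to Λ′. This proves Theorem B, and Theorem A follows. ∎

## 7. Proof of Theorem C

Write c(·) = 2χ(·) + 3σ(·), where σ now denotes signature. This quantity is additive under gluing along closed 3-manifolds. After stabilizing, we may assume that the PALF on W has genus exactly one.

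**Two closed manifolds with the same cap.** The structure ξ is also filled by a symplectic disc bundle W₀. Its zero section C is symplectic, has genus g, and satisfies C² = −n. We have c(W₀) = 1 − 4g.

Apply Eliashberg's construction [El, Theorem 1.1 and §3] to W₀ and the genus one open book on ∂W. It gives a closed symplectic manifold X₀ = W₀ ∪ P. The cap P consists of page-framed 2-handles along the binding, followed by a torus Lefschetz fibration over the disc. After a fibre sum with an elliptic surface, we may assume b₂⁺(P) > 1.

The smooth manifold X = W ∪ P is a torus Lefschetz fibration over S². By the Kas–Moishezon classification [GS, Chapter 8],

$$X\cong E(k)\,\#\,\ell\,\overline{\mathbb{CP}}{}^2,\qquad k\ge2 .$$

Thus c(X) = −ℓ. By the Seiberg–Witten blow-up formula, X contains at most ℓ disjoint smooth (−1)-spheres.

In X₀, successively blow down symplectic (−1)-spheres disjoint from C until none remains. Call the result X′, and let ℓ′ be the number of blow-downs. Since X₀∖C is diffeomorphic to the interior of P, we have ℓ′ ≤ ℓ.

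**Counting the remaining exceptional spheres.** We argue as in [LM, §3.2]. Since b₂⁺(X′) > 1, Taubes' results [T] give the following.

- The exceptional classes e₁, …, e_q of X′ are pairwise orthogonal.
- The class $K_{\min}=K_{X'}-\sum e_i$ satisfies $K_{\min}^2\ge0$.
- For every compatible J, the class $K_{\min}$ is represented by an effective, possibly empty, J-holomorphic cycle.

Choose J so that C is holomorphic and J is generic away from C. Since C has positive genus, no nonconstant holomorphic sphere maps into it. So each eᵢ is represented by an embedded J-holomorphic sphere [Mc]. Each of these spheres meets C, and therefore μᵢ = eᵢ·C ≥ 1.

We claim that q ≤ 2g − 2 + n. This is clear if q ≤ n. Otherwise the effective cycle $\bar C=C+\sum\mu_ie_i$ satisfies

$$\bar C\cdot e_i=0,\qquad \bar C\cdot C=-n+\sum\mu_i^2>0 .$$

By positivity of intersections, $\bar C$ pairs nonnegatively with every J-holomorphic curve. Using adjunction,

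$$0\le K_{\min}\cdot\bar C=K_{X'}\cdot C-\sum\mu_i\le(2g-2+n)-q ,$$

which proves the claim.

It follows that $c(X_0)=K_{\min}^2-q-\ell'\ge-(2g-2+n)-\ell$. Hence

$$c(W)=c(W_0)+c(X)-c(X_0)\le(1-4g)+(2g-2+n)=n-2g-1 .$$

**The Milnor fibres.** The boundary of the Milnor fibre of $z_1^d+z_2^d+z_3^d$ is the Boothby–Wang bundle with n = d and 2g = (d − 1)(d − 2). The bound is therefore (d − 1)(3 − d), which is negative for d ≥ 4.

The Milnor fibre has χ = 1 + (d − 1)³ and 3σ = −(d − 1)(d² + d − 3). So

$$2\chi+3\sigma=2+(d-1)(d^2-5d+5),$$

which is positive for d ≥ 4. Hence it has no such PALF. ∎
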